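\documentclass[12pt]{amsart}

\usepackage[letterpaper,margin=1.1in]{geometry}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\Haus}{\mathcal{H}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cbeta}{\mathring{\beta}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\side}{side}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\Per}{Per}
\newcommand{\lD}{\underline{D}^{m}}
\newcommand{\uD}{\overline{D}^{\,m}}
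\newcommand{\res}{\mathbin{\llcorner}}

\numberwithin{equation}{section}

\begin{document}

\title{A sufficient condition for rectifiability of arbitrary measures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $m\geq 2$. We prove that a locally finite Borel measure $\mu$ on $\RR^n$ is carried by countably many Lipschitz images of $\RR^m$ if, for some $p>0$,
$$\int_0^1 \cbeta_p(x,2r)^2\,\frac{dr}{r+\mu(B(x,r))^{1/m}}<\infty\quad\text{at $\mu$-a.e.~$x$},$$
where $\cbeta_p$ measures $L^p$ approximation by $m$-planes through $x$. The measure may be singular and non-doubling, and nothing is assumed about its densities. The test remains valid when a small fixed fraction of the mass of every ball is ignored, and in that form it holds in all complete doubling metric spaces. For every $m\geq 1$, we determine exactly which powers of the density may be used as a weight in this general test.
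\end{abstract}

\maketitle

\section{Introduction}

Let $m\geq 1$ be an integer and let $\mu$ be a Borel measure on a metric space $(X,d)$. Following Federer \cite{Federer}, we call $\mu$ \emph{$m$-rectifiable} if there are bounded sets $E_i\subset\RR^m$ and Lipschitz maps $f_i:E_i\to X$ such that
$$\mu\Big(X\setminus\bigcup_{i=1}^\infty f_i(E_i)\Big)=0,$$
and \emph{purely $m$-unrectifiable} if every such image is a null set. Absolute continuity with respect to the Hausdorff measure $\Haus^m$ is not part of the definition. Our goal is a pointwise test for rectifiability that can be applied to every locally finite measure. The known tests are built from two quantities.

\begin{definition}[densities]
Write $B(x,r)$ for the closed ball and put $\theta(x,r):=\mu(B(x,r))/r^m$. The \emph{lower} and \emph{upper densities} $\lD(\mu,x)$ and $\uD(\mu,x)$ are the lower and upper limits of $\theta(x,r)$ as $r\downarrow 0$.
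\end{definition}

\begin{definition}[beta numbers]
For $X=\RR^n$, $n>m$, $0<p<\infty$, and $x\in\spt\mu$, let
$$\beta_p(x,r)^p:=\inf_L\int_{B(x,r)}\Big(\frac{\dist(y,L)}{r}\Big)^p\frac{d\mu(y)}{\mu(B(x,r))},$$
where $L$ runs over the affine $m$-planes. The \emph{centered} number $\cbeta_p(x,r)$ is obtained by admitting only planes that contain $x$; cf.~\cite{Kolasinski}.
\end{definition}

Badger and Schul showed that either enough flatness or enough density forces rectifiability. Their first condition extends a theorem of Pajot \cite{Pajot}.

\begin{theorem}[{\cite[Theorems A and B]{BS2}}]\label{t:BS}
Let $\mu$ be a locally finite Borel measure on $\RR^n$.
\begin{enumerate}
\item Let $p\geq 1$. If $0<\lD(\mu,x)\leq\uD(\mu,x)<\infty$ and $\int_0^1\beta_p(x,r)^2\,dr/r<\infty$ at $\mu$-a.e.~$x$, then $\mu$ is $m$-rectifiable.
\item If at $\mu$-a.e.~$x$ the sum of $\diam Q/\mu(Q)$ over the half-open dyadic cubes $Q\ni x$ of side at most $1$ is finite, then $\mu$ is $1$-rectifiable.
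\end{enumerate}
\end{theorem}

For $p=2$, the density assumptions in (1) were weakened by Azzam and Tolsa, and then by Edelen, Naber, and Valtorta.

\begin{theorem}[\cite{AT,ENV}]\label{t:ENV}
Let $\mu$ be a locally finite Borel measure on $\RR^n$. If $\uD(\mu,x)>0$, $\lD(\mu,x)<\infty$, and $\int_0^1\beta_2(x,r)^2\,\theta(x,r)\,dr/r<\infty$ at $\mu$-a.e.~$x$, then $\mu$ is $m$-rectifiable.
\end{theorem}

The measures in Theorem \ref{t:ENV} turn out to be absolutely continuous. For general measures, $1$-rectifiability is characterized in \cite{BS3}. When $m\geq 2$, Lipschitz images that charge singular measures are constructed from bounds on covering numbers in \cite{BS4,BK}; see also \cite{Badger}.

It is natural to try to merge the two halves of Theorem \ref{t:BS}, by asking for less flatness at scales where the density is large. Two examples show what can go wrong for non-doubling measures. Tolsa \cite{Tolsa-p} proved that for $p<2$ the lower density assumption cannot be deleted from (1). Martikainen and Orponen \cite{MO} proved that a bounded, density-normalized sum of squared beta numbers does not imply $1$-rectifiability. We show that a test for all measures results if the planes pass through the center of the ball and the density is taken on a smaller ball than the flatness. In fact, the following weak and intrinsic form of flatness is enough.

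\begin{definition}[flatness up to a fraction of the mass]\label{d:b}
A map $f:A\to\RR^m$ on a set $A\subset X$ is a \emph{$\delta$-chart} if
$$\big|\,d(y,z)^2-|f(y)-f(z)|^2\,\big|\leq\delta^2\quad\text{for all }y,z\in A.$$
For $0<\omega<1$, let $b_\omega(x,r)\in[0,2]$ be the infimum of $\delta/r$ over all $\delta$-charts defined on Borel sets $A$ such that
$$x\in A\subset B(x,r)\quad\text{and}\quad\mu(B(x,r)\setminus A)\leq\omega\,\mu(B(x,r)).$$
\end{definition}

\begin{remark}
A $\delta$-chart changes distances by at most $\delta$. The existence of a $\delta$-chart passes to closures and to Hausdorff limits, so $b_\omega$ is a Borel function when closed balls are compact. In $\RR^n$, the orthogonal projection onto an $m$-plane is a $2\delta$-chart on the $\delta$-neighborhood of the plane. By Chebyshev's inequality,
\begin{equation}\label{e:cheb}
b_\omega(x,r)\leq 2\omega^{-1/p}\,\cbeta_p(x,r)\quad\text{for all }0<p<\infty.
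\end{equation}
Related intrinsic coefficients, and their comparison with squared beta numbers, are studied in \cite{Violo,FV}.
\end{remark}

Recall that $X$ is \emph{doubling} with constant $N$ if every ball is covered by $N$ balls of half the radius. This is a property of the space, not of the measure. For $s>0$ and $\lambda\geq 0$, put
\begin{equation}\label{e:J}
J^\lambda(x):=\int_0^1 b_\omega(x,2r)^2\,\min\{1,\theta(x,r)^{-s}\}\,\chi_{\{\theta(x,2r)\geq\lambda\}}\,\frac{dr}{r}.
\end{equation}
The main case is $\lambda=0$, in which the last factor is absent.

\begin{maintheorem}\label{t:A}
Let $m\geq 1$, $0<s\leq 1/m$, and $s<1$. For each $N$ there is $\omega=\omega(N,m,s)>0$ with the following property. If $X$ is a complete metric space that is doubling with constant $N$, and $\mu$ is any locally finite Borel measure on $X$, then the restriction of $\mu$ to each of the following sets is $m$-rectifiable:
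\begin{enumerate}
\item $\{x: J^0(x)<\infty\}$;
\item $\{x:\uD(\mu,x)>0\text{ and }J^\lambda(x)<\infty\text{ for all }\lambda>0\}$.
\end{enumerate}
\end{maintheorem}

\begin{corollary}\label{c:euclid}
Let $2\leq m<n$ and $0<p<\infty$. If $\mu$ is a locally finite Borel measure on $\RR^n$ and
\begin{equation}\label{e:euclid}
\int_0^1\cbeta_p(x,2r)^2\,\frac{dr}{r+\mu(B(x,r))^{1/m}}<\infty\quad\text{at $\mu$-a.e.~$x$},
\end{equation}
then $\mu$ is $m$-rectifiable.
\end{corollary}

Theorem \ref{t:A} implies Theorem \ref{t:BS}(1), for all $p>0$, as well as Theorem \ref{t:ENV}; see \S5. Bounding $\cbeta_p$ by $1$ in \eqref{e:euclid} gives a higher-dimensional counterpart of Theorem \ref{t:BS}(2). We also obtain a characterization that has no density hypothesis. By \cite{Tolsa-p}, its uncentered version is false for $p<2$.

\begin{corollary}\label{c:char}
Let $1\leq m<n$ and $0<p\leq 2$. A locally finite Borel measure $\mu\ll\Haus^m$ on $\RR^n$ is $m$-rectifiable if and only if $\int_0^1\cbeta_p(x,r)^2\,dr/r<\infty$ at $\mu$-a.e.~$x$.
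\end{corollary}

Our second result says that the range of $s$ in Theorem \ref{t:A} is exact, and that both the centering and the two radii are needed.

\begin{maintheorem}\label{t:B}
Let $m\geq 1$ and $s>0$. In each of the following cases, there is a purely $m$-unrectifiable probability measure on a Euclidean space such that $J^0<\infty$ almost everywhere, for every $0<\omega<1$:
\begin{enumerate}
\item $s>1/m$;
\item $m=s=1$;
\item the requirement $x\in A$ is deleted from Definition \ref{d:b};
\item $b_\omega(x,2r)$ is replaced by $b_\omega(x,r)$ in \eqref{e:J}.
\end{enumerate}
\end{maintheorem}

\begin{remark}
We do not characterize singular rectifiable measures. For example, the four-corner Cantor set with $4^k$ squares of side $4^{-k}(k+1)^{-2}$ lies in a rectifiable curve. For $m\geq 2$, the product of its natural measure with Lebesgue measure on $[0,1]^{m-1}$ is therefore $m$-rectifiable, but it fails \eqref{e:euclid} with $p=2$. We also make no attempt to find the best value of $\omega$.
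\end{remark}

The proof of Theorem \ref{t:A} has three parts. In \S2 we parameterize a measure by a map of bounded variation, given a tree of sets on which the quantity $(\text{size})^{ms}(\text{mass})^{1-s}$ is summable. This takes the place of the trees in \cite{BS2} and the square packings in \cite{BS4}. In \S3 we prove a metric Reifenberg lemma for sets with holes, in the spirit of \cite{CC,DT}. In \S4 we build the tree. Stopping at high and low density and regularizing the stopping time are standard devices \cite{DS,AT}, and the gain on balls where the measure is nearly $(m-1)$-dimensional is an idea used in \cite{ENV}. The corollaries are proved in \S5 and Theorem \ref{t:B} in \S6.

\section{Proof of Theorem \ref{t:A}, part I: trees}

In \S\S2--4, $X$, $\mu$, $m$, and $s$ are as in Theorem \ref{t:A}. In particular, closed balls are compact.

\begin{definition}[bundled tree]
A \emph{bundled tree} with constant $K$ is a rooted tree whose vertices $Q$ are labeled by nonempty Borel subsets of $X$ (also denoted $Q$) and by positive \emph{sizes} $\ell(Q)\geq\diam Q$, subject to two rules. First, each vertex $R$ is the disjoint union of its finitely many children, which have size at most $\ell(R)/4$. Second, the children of $R$ are partitioned into \emph{bundles}, and for each bundle $\cB$ there are points $z_Q\in\RR^m$ such that
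\begin{equation}\label{e:bundle}
\dist(Q,Q')+\ell(Q)+\ell(Q')\leq|z_Q-z_{Q'}|\leq K\ell(R)\quad\text{for distinct }Q,Q'\in\cB.
\end{equation}
The \emph{cost} of $\cB$ is $\ell(R)^{ms}\mu(\cB)^{1-s}$, where $\mu(\cB):=\sum_{Q\in\cB}\mu(Q)$. The cost of the tree is the sum of the costs of its bundles. A \emph{finite} bundled tree is defined in the same way, except that its leaves have no children.
\end{definition}

A single child may always form a bundle by itself. We write $\Phi(Q):=\ell(Q)^{ms}\mu(Q)^{1-s}$.

\begin{theorem}\label{t:tree}
If $Q_0$ is the root of a bundled tree of finite cost, then $\mu\res Q_0$ is $m$-rectifiable.
\end{theorem}

A \emph{polyhedron} is a finite union $S$ of $m$-dimensional compact convex polytopes in $\RR^m$. It has volume $|S|$ and perimeter $\Per S=\Haus^{m-1}(\partial S)$. Partitions into polyhedra are understood up to null sets.

\begin{lemma}\label{l:cut}
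Let $S$ be a polyhedron and let $v_1,\dots,v_k>0$ have sum $|S|$.
\begin{enumerate}
\item There is a partition of $S$ into polyhedra with $|S_i|=v_i$ and
$$\sum_i\Per S_i\leq\Per S+8m\sum_i v_i^{1-1/m}.$$
\item Given distinct points $z_1,\dots,z_k$ in a ball $B(z,\varrho)\subset\RR^m$, there is a partition of $S$ into polyhedra with $|S_i|=v_i$ and
$$\sum_{i<j}|z_i-z_j|\,\Haus^{m-1}(S_i\cap S_j)\leq\varrho\Per S.$$
\end{enumerate}
\end{lemma}

\begin{proof}
(1) By induction, it suffices to cut off one piece of volume $a^m<|S|$ along an interface of area at most $4ma^{m-1}$. Averaging over translations, we find a grid of cubes $W$ of side $a$ with $\sum_W\Haus^{m-1}(S\cap\partial W)\leq 2m|S|/a$. List the cubes with $|S\cap W|>0$ in increasing order of $\Haus^{m-1}(S\cap\partial W)/|S\cap W|$. Take the longest initial segment that contains volume at most $a^m$ of $S$. Its cubes contribute an interface of area at most $2ma^{m-1}$. Make up the missing volume by intersecting $S$ with a box inside the next cube. This adds area at most $2ma^{m-1}$.

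(2) We use a power diagram, as in \cite{AHA}. The function
$$c\mapsto\int_S\max_i(\langle u,z_i\rangle-c_i)\,du+\sum_ic_iv_i$$
is unchanged when a constant is added to all $c_i$, and it is coercive on $\{\min_i c_i=0\}$. Thus it has a minimum. Its $i$-th partial derivative is $v_i-|S_i|$, where $S_i$ is the part of $S$ on which the $i$-th term is largest. Hence $|S_i|=v_i$ at the minimum. Along $S_i\cap S_j$, the outer normal $\mathbf n$ of $S_i$ is $(z_j-z_i)/|z_j-z_i|$. Summing the identities $\int_{\partial S_i}\langle z_i-z,\mathbf n\rangle=0$ gives
\[\sum_{i<j}|z_i-z_j|\,\Haus^{m-1}(S_i\cap S_j)=\sum_i\int_{\partial S_i\cap\partial S}\langle z_i-z,\mathbf n\rangle\leq\varrho\Per S.\qedhere\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:tree}]
Let $c>0$. The bundles with $\mu(\cB)<c\,\ell(R)^m$ have total mass at most $c^s$ times the cost of the tree. For every other bundle, $\ell(R)\mu(\cB)^{1-1/m}$ is at most $c^{s-1/m}$ times its cost. Since $c$ is arbitrary, we may remove the mass of the former bundles from $\mu$, delete all null vertices, and assume that
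$$\sum_R c(R)<\infty,\quad\text{where}\quad c(R):=\ell(R)\sum_{\cB\text{ below }R}\mu(\cB)^{1-1/m}.$$
After splitting each bundle into at most $C(m,K)$ parts, we may also assume that the points $z_Q$ of each bundle below $R$ lie in a ball of radius $\ell(R)/4$.

We assign to each vertex $Q$ a polyhedron $S_Q$ of volume $\mu(Q)$, starting with a cube $S_{Q_0}$. Given $S_R$, partition it into polyhedra $S_\cB$ of volume $\mu(\cB)$ by Lemma \ref{l:cut}(1). Then partition each $S_\cB$ into polyhedra $S_Q$, $Q\in\cB$, by Lemma \ref{l:cut}(2). By \eqref{e:bundle},
$$\sum_{Q\in\cB}\ell(Q)\Per S_Q\leq\frac{\ell(R)}4\Per S_\cB+\sum_{\{Q,Q'\}\subset\cB}|z_Q-z_{Q'}|\,\Haus^{m-1}(S_Q\cap S_{Q'})\leq\frac{\ell(R)}2\Per S_\cB.$$
Thus the sum of $\ell(Q)\Per S_Q$ over the children of $R$ is at most $\frac12\ell(R)\Per S_R+4m\,c(R)$. It follows that $\sum_R\ell(R)\Per S_R<\infty$. Define a measure on $\RR^m$ by
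$$\sigma:=\sum_{\{Q,Q'\}}\diam(Q\cup Q')\,\Haus^{m-1}\res(S_Q\cap S_{Q'}),$$
where the sum is over pairs of distinct siblings. For children of $R$, we have $\diam(Q\cup Q')\leq|z_Q-z_{Q'}|$ within a bundle, and $\diam(Q\cup Q')\leq\ell(R)$ in any case. So the children of $R$ contribute mass at most $\ell(R)\sum_\cB\Per S_\cB\leq\ell(R)\Per S_R+8m\,c(R)$. Therefore $\sigma$ is finite, and $\mathcal M\sigma(u):=\sup_r\sigma(B(u,r))/r^m$ is finite almost everywhere.

Pick $x_Q\in Q$, and let $f_k=x_Q$ on the interior of $S_Q$ for each $Q$ of generation $k$. Off a null set, $f_k$ converges uniformly to a map $f:S_{Q_0}\to X$. The image of Lebesgue measure under $f$ is $\mu\res Q_0$, because both are the weak limit of the measures $\sum\mu(Q)\delta_{x_Q}$, summed over generation $k$.

If $\phi:X\to\RR$ is $1$-Lipschitz, then the step function $v=\phi\circ f_k$ satisfies $|Dv|\leq\sigma$ in the interior of $S_{Q_0}$. Indeed, each interface of generation $k$ lies in the interface between two sibling ancestors. Every function $v$ of bounded variation on a cube obeys
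$$|v(u)-v(u')|\leq C(m)\,|u-u'|\,\big(\mathcal M|Dv|(u)+\mathcal M|Dv|(u')\big)$$
at its Lebesgue points, by the Poincar\'e inequality and telescoping; cf.~the proof of \cite[Theorem 5.34]{AFP}. Take $\phi=d(\cdot,f_k(u))$ and let $k\to\infty$. We find that, off a null set, $f$ is Lipschitz on $\{\mathcal M\sigma\leq j\}$ for each $j$. Exhausting these sets by compact subsets completes the proof.
\end{proof}

In our application, the images in $\RR^m$ of sets of different sizes may pile up on top of one another, so that \eqref{e:bundle} fails. The next lemma removes them in layers.

\begin{lemma}\label{l:layers}
Let $\ell,\Theta>0$ and $L\geq 1$. Let $\cF$ be a finite family of disjoint nonempty Borel sets $Q$ with positive sizes $\diam Q\leq\ell(Q)\leq\ell/4$. Suppose that $\mu(Q)\leq\Theta\,\ell(Q)^m$, and that there are points $u_Q\in\RR^m$ with
$$|u_Q-u_{Q'}|\leq L\ell\quad\text{and}\quad\dist(Q,Q')\leq L\big(|u_Q-u_{Q'}|+\ell(Q)+\ell(Q')\big).$$
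Then $\cF$ is the set of leaves of a finite bundled tree, with constant $K(m,L)$ and root of size $\ell$, whose cost is at most $C(m,s,L)\big(\ell^m\Theta^{1-s}+\sum_{Q\in\cF}\Phi(Q)\big)$.
\end{lemma}

\begin{proof}
Let the \emph{shadow} $I_Q$ be the half-open dyadic cube that contains $u_Q$ and has side in $[\ell(Q),2\ell(Q))$. Put $L'=10mL$. If the members of a nonempty family $\cG\subset\cF$ have their shadows in a dyadic cube $I$, let $(I,\cG)$ denote the set $\bigcup\cG$ with size $L'\side I$. This size is at least its diameter. The centers of disjoint dyadic cubes are separated by at least half the sum of their sides. Consequently, if $I_1,I_2,\dots$ are disjoint dyadic subcubes of $I$, and for each $i$ we take either a vertex $(I_i,\cG_i)$ or one set $Q$ with shadow $I_i$, then these form an admissible bundle below $(I,\cG)$: in \eqref{e:bundle}, use the centers of the $I_i$ multiplied by $C(m,L)$.

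Let $a\in(\ell/8L',\ell/4L']$ be a power of $2$. Each $Q$ with $\mu(Q)=0$ or $\side I_Q>a$ becomes a child of the root in its own bundle, at cost at most $C\Phi(Q)$. Sort the other sets into families $\cG$, according to the dyadic cube $I\supset I_Q$ of side $a$ and the integer $j\geq 0$ for which
$$\vartheta/2<\mu(Q)/|I_Q|\leq\vartheta,\qquad\vartheta=2^{-j}\Theta.$$
At most $C$ cubes $I$ occur. Each of these vertices $(I,\cG)$ becomes a child of the root in its own bundle, at cost comparable to
\begin{equation}\label{e:top}
\Phi(I,\cG)\leq C\vartheta^{1-s}\ell^{ms}\Big(\sum_{Q\in\cG}|I_Q|\Big)^{1-s}\leq C\vartheta^{1-s}\ell^m+C\sum_{Q\in\cG}\Phi(Q).
\end{equation}
Since $s<1$, the sum of \eqref{e:top} over $I$ and $j$ obeys the desired bound.

The children of a vertex $(I,\cG)$ are defined as follows. Let $I_1,I_2,\dots$ be the maximal shadows of members of $\cG$. If $\sum|I_i|\geq 4^{-m}|I|$, select one set with shadow $I_i$ for each $i$, make the selected sets a bundle of leaves, remove them, and repeat. The cost of such a bundle is at most $C\vartheta^{1-s}\sum|I_i|$, and hence at most $C\sum\Phi(Q)$, summed over its members. Once $\sum|I_i|<4^{-m}|I|$, group the remaining sets into vertices $(I_i,\cG_i)$, and let these form the last bundle. It costs at most $\Phi(I,\cG)$, and H\"older's inequality gives
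$$\sum_i\Phi(I_i,\cG_i)\leq 4^{-ms}\Phi(I,\cG).$$
Sizes drop by a factor of at least $4$ at each step, so the process ends. The total cost of the last bundles is bounded by a geometric series times the sum of \eqref{e:top}.
\end{proof}

\section{Proof of Theorem \ref{t:A}, part II: regular points}

Write $b=b_\omega$. In this section we fix $0<\eta<1/100$, a small $\eps>0$, a density $\Theta>0$, and a scale $\ell>0$. No constant depends on $\Theta$ or $\ell$.

\begin{definition}[thin sets and regular points]
A set $T\subset X$ is \emph{thin at scale $r$} if for every $\varrho\in[\eta r,r]$ it is covered by at most $(10r/\varrho)^{m-1}$ balls of radius $\varrho$. A point $x$ is \emph{regular above} $t\in(0,\ell]$ if
\begin{itemize}
\item[(R1)] $\mu(B(x,r))\leq\eta^{-1}\Theta r^m$ for all $r\in(t,\ell]$;
\item[(R2)] $\mu(B(x,r)\setminus T)>\eta\Theta r^m$ for all $r\in(t,\ell]$ and all closed $T$ thin at scale $r$;
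\item[(R3)] $\int_t^\ell b(x,r)^2\,dr/r\leq\eps$.
\end{itemize}
\end{definition}

Subsets and closures of thin sets are thin. Taking $T=\emptyset$ in (R2) gives a lower bound for the mass of the ball.

\begin{lemma}\label{l:rigid}
Let $f,f'$ be $\delta$-charts on $A$, where $\delta\leq\eta r/10$. Suppose that $A'\subset A$ has diameter at most $2r$ and is not thin at scale $r$. Then, with $C=C(m,\eta)$:
\begin{enumerate}
\item every affine map $H$ satisfies $r\|DH\|\leq C\sup_{A'}|H\circ f|$;
\item there is an affine map $T$ such that $\sup_A|f-T\circ f'|\leq C\delta^2/r$ and $DT$ is within $C\delta^2/r^2$ of an orthogonal matrix.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that $f(A')$ lies within $\eta r/10$ of a hyperplane. For $\varrho\in[\eta r,r]$, a $\varrho$-separated subset of $A'$ then projects to a $0.7\varrho$-separated subset of a ball of radius $3r$ in that hyperplane. So it has at most $(10r/\varrho)^{m-1}$ points, and $A'$ is thin, a contradiction. Hence there are $a_0,\dots,a_m\in A'$ such that each $f(a_i)$ is at distance at least $\eta r/10$ from the affine span of its predecessors. The matrix $P$ with rows $f(a_i)-f(a_0)$ satisfies $\|P^{-1}\|\leq C/r$, which proves (1).

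Define $P'$ in the same way from $f'$. By polarization,
$$P(f(y)-f(a_0))=P'(f'(y)-f'(a_0))+O(\delta^2)\quad\text{for all }y\in A.$$
In particular, $PP^*=P'P'^*+O(\delta^2)$. Take $T(u)=f(a_0)+P^{-1}P'(u-f'(a_0))$.
\end{proof}

\begin{lemma}\label{l:embed}
There is an absolute constant $C_0\geq 1$ with the following property. Let $\xi>0$, and let $\eps$ and $\omega$ be small in terms of $N,m,\eta,\xi$. Suppose that $\diam G\leq\ell/100$ and that each $x\in G$ is regular above some $t(x)\in(0,\ell/100]$. Then there is $g:G\to\RR^m$ such that
\begin{equation}\label{e:embed}
\big|\,|g(x)-g(x')|-d(x,x')\,\big|\leq\xi\,d(x,x')+C_0\big(t(x)+t(x')\big)\quad\text{for all }x,x'\in G.
\end{equation}
\end{lemma}

\begin{proof}
We choose a small $q\leq 1/100$ first, and $\eps$ and $\omega$ afterwards. In this proof, $C$ and $O(\cdot)$ depend only on $N,m,\eta$, while $C_q$ may also depend on $q$.

\emph{Step 1: charts.} Put $r_j=q^j\ell/100$, $G_0=G$, and $G_j=\{x\in G:t(x)\leq q^2r_j\}$ for $j\geq 1$. Let $V_j$ be a maximal subset of $G_j$ with mutual distances greater than $r_j$. Note that $V_0$ is a single point. For $x\in G_j$, let
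$$e_j(x):=2^{-j}\eps+\int_{50r_j}^{100r_j}b(x,r)^2\,\frac{dr}r,\quad\text{so that}\quad\sum_{j:\,x\in G_j}e_j(x)\leq 3\eps.$$
Given $v\in V_j$, take a point of $G_j\cap B(v,10r_j)$ at which $e_j$ is at most twice its infimum on that set, and use Definition \ref{d:b} there at a suitable radius in $[50r_j,100r_j]$. By (R1), we obtain a Borel set $A_v\subset B(v,20r_j)$ with
\begin{equation}\label{e:most}
\mu(B(v,20r_j)\setminus A_v)\leq C\omega\Theta r_j^m,
\end{equation}
and a map $f_v:A_v\to\RR^m$ that is a $Ce_j(x)^{1/2}r_j$-chart for every $x\in G_j\cap B(v,10r_j)$.

For $x\in G_j$, put $V_j(x)=V_j\cap B(x,10r_j)$. Let $D_j(x)$ be the intersection of $B(x,2r_j)$ with all the sets $A_v$ for $v\in V_j(x)$ and, if $j\geq 1$, for $v\in V_{j-1}(x)$. By \eqref{e:most}, $\mu(B(x,2r_j)\setminus D_j(x))\leq C_q\omega\Theta r_j^m$. If $\omega$ is small, (R2) shows that $D_j(x)$ is not thin at scale $2r_j$, and that we can pick
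\begin{equation}\label{e:yj}
y_j(x)\in D_j(x)\quad\text{with}\quad d(x,y_j(x))\leq 2\max\{t(x),q^3r_j\}.
\end{equation}

\emph{Step 2: aligning the charts.} We will define affine maps $L_v$ and set $g_v=L_v\circ f_v$, starting from the identity at level $0$. For $x\in G_j$, let $a_j(x)$ be the largest distance from $DL_v$ to the orthogonal group for $v\in V_j(x)$, and let
$$\alpha_j(x):=r_j^{-1}\max_{v,v'\in V_j(x)}\ \sup_{A_v\cap A_{v'}}|g_v-g_{v'}|.$$
Thus $a_0=\alpha_0=0$. Assume that level $j$ has been built and that $a_j,\alpha_j\leq 1$. Fix a smooth function $\phi\geq 0$ that equals $1$ on $[0,2]$ and $0$ on $[3,\infty)$. Wherever the expressions make sense, put
$$\varphi_v(y)=\frac{\phi(d(y,v)/r_j)}{\sum_{v'\in V_j}\phi(d(y,v')/r_j)},\qquad\Gamma_j=\sum_{v\in V_j}\varphi_vg_v.$$
In particular, $\Gamma_j$ is defined on each set $D_{j+1}(x)$.

Let $w\in V_{j+1}$. Choose $v_0\in V_j\cap B(w,r_j)$, and write $f=f_{v_0}$ and $\mathcal N=V_j\cap B(w,4r_j)$. The choices below depend only on $w$. The estimates hold for every $x\in G_{j+1}\cap B(w,10r_{j+1})$, with $\alpha=\alpha_j(x)$ and $e=e_j(x)+e_{j+1}(x)$.

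For $v\in\mathcal N$, Lemma \ref{l:rigid} with $A'=D_j(w)$ gives an affine map $H_v$ such that, on $A_v\cap A_{v_0}$,
$$g_v-g_{v_0}=H_v\circ f+O(er_j),\qquad|H_v\circ f|+r_j\|DH_v\|\leq C(\alpha+e)r_j.$$
If $j\geq 1$, then by (R2) and \eqref{e:most} each $v\in\mathcal N$ is within $2q^2r_j$ of a point $\tilde v\in A_{v_0}$. Put
$$\psi_v(u)=\frac{\phi(|u-f(\tilde v)|/r_j)}{\sum_{v'\in\mathcal N}\phi(|u-f(\tilde v')|/r_j)}.$$
If $j=0$, put $\psi_{v_0}=1$. Let $u_0=f(y_{j+1}(w))$. The ball $B(u_0,50r_{j+1})$ contains $f(A_w\cap A_{v_0})$, and the denominator of $\psi_v$ is at least $1$ on it. Since $\eps$ is small in terms of $q$, we have $\varphi_v=\psi_v\circ f+O(q^2)$ on $A_w\cap A_{v_0}$. On the same ball, $\Psi=\sum_{v\in\mathcal N}\psi_vH_v$ satisfies $\|D^i\Psi\|\leq C(\alpha+e)r_j^{1-i}$ for $i=0,1,2$. If $\Psi^1$ is its first-order Taylor polynomial at $u_0$, then
$$\Gamma_j=g_{v_0}+\sum_{v\in\mathcal N}\varphi_v(g_v-g_{v_0})=(L_{v_0}+\Psi^1)\circ f+O\big((q^2\alpha+e)r_j\big)\quad\text{on }D_{j+1}(x).$$
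Lemma \ref{l:rigid}(2) with $A'=D_{j+1}(w)$ gives an affine map $T$, with derivative within $C_qe$ of an orthogonal matrix, such that $|f-T\circ f_w|\leq C_qer_j$ on $A_w\cap A_{v_0}$. Define $L_w:=(L_{v_0}+\Psi^1)\circ T$. Then
\begin{equation}\label{e:close}
|g_w-\Gamma_j|\leq(Cq\alpha+C_qe)\,r_{j+1}\quad\text{on }D_{j+1}(x),
\end{equation}
and $a_{j+1}(x)\leq a_j(x)+C\alpha+C_qe$.

Now let $w,w'\in V_{j+1}(x)$. By Lemma \ref{l:rigid}(2), $g_w-g_{w'}=H\circ f_w+O(er_{j+1})$ on $A_w\cap A_{w'}$ for some affine $H$. Estimate \eqref{e:close} bounds $H\circ f_w$ on $D_{j+1}(x)$, and Lemma \ref{l:rigid}(1) extends this bound to $A_w$, with the loss of a factor $C$. Therefore $\alpha_{j+1}(x)\leq Cq\,\alpha_j(x)+C_qe$. Fix $q$ so that $Cq\leq 1/2$. Summing the two recursions, we obtain
\begin{equation}\label{e:small}
a_{j+1}(x)+\sum_{i\leq j+1}\alpha_i(x)\leq C_q\eps.
\end{equation}
For small $\eps$, this lets the induction continue.

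\emph{Step 3: the map $g$.} For $x\in G_j$, choose $v_j(x)\in V_j\cap B(x,r_j)$ and let $p_j(x)=g_{v_j(x)}(y_j(x))$. Define $g(x)=p_j(x)$ for the last $j$ such that $x\in G_j$. If $\eps$ is small, then by \eqref{e:close} and \eqref{e:small} each $g_v$ of level $j$ changes distances by at most $q^3r_j$, we have $\alpha_j\leq q^3$, and $|g_{v_{j+1}(x)}-g_{v_j(x)}|\leq q^3r_j$ on $D_{j+1}(x)$. Moreover, $t(x)\leq q^3r_j$ when $x\in G_{j+1}$. Telescoping with \eqref{e:yj} gives
$$|g(x)-p_j(x)|\leq 2t(x)+C'q^3r_j\quad\text{for all }x\in G_j,$$
where $C'$ denotes an absolute constant. Given $x\neq x'$, let $j$ be the last index such that $x,x'\in G_j$ and $d(x,x')\leq r_j$. Both $y_j(x)$ and $y_j(x')$ belong to $A_{v_j(x)}$. Comparing them by means of $g_{v_j(x)}$, we bound the left side of \eqref{e:embed} by $4t(x)+4t(x')+C'q^3r_j$. By the choice of $j$, either $d(x,x')>qr_j$ or $\max\{t(x),t(x')\}>q^3r_j$. This proves \eqref{e:embed}, provided that $q$ was also chosen with $C'q^2\leq\xi$.
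\end{proof}

From now on, $M:=1000C_0$. The next lemma is where the centering is used.

\begin{lemma}\label{l:pack}
For $0<\zeta<1/100$ there are constants $c(\zeta)>0$ and $C(\zeta)$, depending only on $N,m,\zeta$, such that the following holds when $\eps$ and $\omega$ are small in terms of $N,m,\eta,\zeta$. Let $G$ and $t$ be as in Lemma \ref{l:embed}. Suppose that finitely many points $y_i\in X$ and numbers $0<h_i\leq\ell/100$ satisfy:
\begin{enumerate}
\item $Mt(x_i)+d(x_i,y_i)\leq 1.1h_i$ for some $x_i\in G$;
\item $b(y_i,r)<c(\zeta)$ for some $r\in[1.3h_i,1.4h_i]$;
\item $d(y_i,y_j)\geq\zeta\max\{h_i,h_j\}$ for $i\neq j$.
\end{enumerate}
Then $\sum\{h_i^m:y_i\in B(z,\varrho),\ h_i\leq\varrho\}\leq C(\zeta)\varrho^m$ for every ball $B(z,\varrho)$.
\end{lemma}

\begin{proof}
Let $c=c(\zeta)<\zeta/1000$ be small, and take $g$ from Lemma \ref{l:embed} with $\xi=c$. Fix $i$, write $x,y,h$ for $x_i,y_i,h_i$, and let $Z=\{x_j:h_j\leq ch\}$. We claim that there is a point $u_i\in\RR^m$ such that
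\begin{equation}\label{e:hole}
|u_i-g(x)|\leq 3h\quad\text{and}\quad\dist(u_i,g(Z))\geq\zeta h/200.
\end{equation}
Note that $C_0t(x)\leq h/900$, while each $z\in Z$ has $C_0t(z)\leq ch/900$ and $d(y,z)\geq\zeta h/2$. If $\dist(y,Z)>1.15h$, then $\dist(x,Z)\geq h/20$, and $u_i=g(x)$ will do.

Otherwise, let $z_0$ be a point of $Z$ nearest to $y$, and put $Z'=Z\cap B(z_0,h/10)\subset B(y,1.25h)$. By (2) and (R1), there is a $1.4ch$-chart $f$ on a set $A\ni y$ with
$$\mu(B(y,1.3h)\setminus A)\leq\omega\mu(B(x,3h))\leq\omega\eta^{-1}\Theta(3h)^m<\eta\Theta(ch)^m.$$
By (R2), each $z\in Z'$ is within $ch$ of a point $\tilde z\in A$. The mutual distances of the points $f(\tilde z)$ and those of the points $g(z)$, $z\in Z'$, therefore agree up to $5ch$. Every isometry between subsets of $\RR^m$ extends to $\RR^m$. So by compactness, if $c$ is small in terms of $m$ and $\zeta$, there is an isometry $U$ of $\RR^m$ with $|Uf(\tilde z)-g(z)|\leq\zeta h/1000$ on $Z'$. The point $u^*=Uf(y)$ then satisfies
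$$\big|\,|u^*-g(z)|-d(y,z)\,\big|\leq\zeta h/500\quad\text{for all }z\in Z'.$$
Let $u_i$ be the point of the segment $[g(z_0),u^*]$ at distance $\zeta h/100$ from $g(z_0)$. For $z\in Z'$, the choice of $z_0$ gives
$$|u_i-g(z)|\geq|u^*-g(z)|-|u^*-g(z_0)|+\zeta h/100\geq\zeta h/200.$$
For $z\in Z\setminus Z'$, we have $|g(z)-g(z_0)|\geq h/20$. Since $d(x,z_0)\leq 2.25h$, this proves \eqref{e:hole}.

Suppose that $B(u_i,ch_i)$ meets $B(u_j,ch_j)$, where $h_j\leq h_i$. Then $|u_i-g(x_j)|\leq ch_i+4h_j$. Thus $h_j>ch_i$ by \eqref{e:hole}, and $d(y_i,y_j)\leq 12h_i$ by \eqref{e:embed}. By (3) and doubling, the balls $B(u_i,ch_i)$ have overlap bounded in terms of $N,m,\zeta$. Those that appear in the sum lie in one ball of $\RR^m$ of radius $20\varrho$. Compare volumes.
\end{proof}

\section{Proof of Theorem \ref{t:A}, part III: stopping times}

We use small parameters, chosen in the following order: $\kappa\leq 10^{-4}/M$; then $\eta$ and $\gamma$; then $\eps$ and $\omega$; then $\eps_1$. All of them depend only on $N,m,s$. Constants $C$ depend only on $N,m,s$. Constants $C_\kappa,c_\kappa$ may also depend on $\kappa$, and constants $C_*$ on all the parameters. None depends on $\mu$ or $\lambda$.

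\subsection*{Reductions}
Suppose that the theorem fails. Then one of the two sets in its statement contains a compact set $E_0\subset\spt\mu$ of positive measure such that $\mu\res E_0$ is purely $m$-unrectifiable. In case (1), let $\lambda=0$. In case (2), we may assume that $\uD(\mu,\cdot)>c_0>0$ on $E_0$, and we fix $\lambda>0$ small in terms of $c_0$ and the parameters. Let $J(x;r,r')$ be the integral in \eqref{e:J} taken over $[r,r']$. By Egorov's theorem, there are $r_1\in(0,1)$ and a compact set $E\subset E_0$ of positive measure with
\begin{equation}\label{e:E}
J(x;0,r_1)\leq\eps_1\quad\text{for all }x\in E.
\end{equation}
By the $5r$-covering lemma, the points $x\in E$ such that $\mu(B(x,r)\setminus E)>\gamma\mu(B(x,5r))$ for some $r\leq r_1$ lie in a set of measure at most $\gamma^{-1}\mu(\{0<\dist(\cdot,E)\leq r_1\})$. This tends to $0$ with $r_1$. After decreasing $r_1$, we obtain a compact set $F\subset E$ of positive measure with
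\begin{equation}\label{e:F}
\mu(B(x,r)\setminus E)\leq\gamma\,\mu(B(x,5r))\quad\text{for all }x\in F,\ r\leq r_1.
\end{equation}
Choose $x_0\in F$ and $r_0\leq r_1$ such that $F_0:=F\cap B(x_0,r_0)$ has positive measure, and let $U:=B(x_0,5r_0)$. In case (2), we also arrange that
\begin{equation}\label{e:start}
c_0r_0^m\leq\mu(U)\leq C\mu(F_0).
\end{equation}
To do so, apply the covering argument to $F$, to find $x_0\in F$ with $\mu(B(x_0,r)\setminus F)\leq\frac14 5^{-m}\mu(B(x_0,5r))$ for all small $r$. There are arbitrarily small $r$ with $\theta(x_0,r)>c_0$ and $\theta(x_0,5r)\leq 2\theta(x_0,r)$, for otherwise iteration would make $\theta(x_0,\cdot)$ unbounded on a compact subinterval of $(0,\infty)$. Any small $r$ of this kind will serve as $r_0$.

\subsection*{The generations}
We define decreasing compact sets $F_k$ and decreasing $\kappa$-Lipschitz functions $\rho_k:X\to(0,r_0]$, starting from $F_0$ and $\rho_0\equiv r_0$. Given $F_k$ and $\rho_k$, let $V_k$ be a maximal subset of $F_k$ with
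$$d(v,v')\geq 10^{-4}\max\{\rho_k(v),\rho_k(v')\}\quad\text{for }v\neq v'.$$
We regard the finite sets $V_k$ as disjoint sets of \emph{vertices}. For $v\in V_k$, put
$$\rho_v=\rho_k(v),\quad B_v=B(v,\rho_v),\quad\Theta_v=\theta(v,\rho_v),\quad\Phi_v=\rho_v^{ms}\mu(B_v)^{1-s}=\rho_v^m\Theta_v^{1-s},$$
and let $P_k=\sum_{v\in V_k}\Phi_v$. The balls $B(v,2\cdot10^{-4}\rho_v)$ cover $F_k$, and the balls $B_v$ of one generation have overlap at most $C$. Our main task is to prove that $\sum P_k<\infty$.

Call $v$ \emph{active} if $\Theta_v\geq 14^m\lambda/\eta$. Let $F_{k+1}$ be the part of $F_k$ covered by the balls $B(v,2\cdot10^{-4}\rho_v)$ of active $v\in V_k$. If there are none, the construction stops. For active $v$, we use the terminology of \S3 with $\Theta=\Theta_v$ and $\ell=\rho_v/2$. For $x\in E_v:=E\cap B(v,10^{-3}\rho_v)$, let $t_v^*(x)$ be the infimum of those $t\in(0,\ell]$ above which $x$ is regular.

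The set $\bigcap_{\tau>0}\overline{\{t_v^*\leq\tau\}}$ has a bi-Lipschitz embedding into $\RR^m$. To see this, apply Lemma \ref{l:embed} to $\{t^*_v\leq\tau\}$ with $t\equiv\tau$, evaluate the resulting maps at nearby points, and take a limit along an ultrafilter as $\tau\to0$. This subset of $E$ is therefore null. Hence there is $0<\tau_v\leq\ell/100$ such that
\begin{equation}\label{e:tau}
\mu\big(\overline{\{t_v^*\leq\tau_v\}}\big)\leq\gamma\mu(B_v).
\end{equation}
Put $t_v=\max\{t_v^*,\tau_v\}$. Each $x\in E_v$ is regular above $t_v(x)$, so Lemmas \ref{l:embed} and \ref{l:pack} apply to $G_v:=\{x\in E_v:t_v(x)\leq\rho_v/200\}$. Finally, define
$$h(y):=\inf\{Mt_v(x)+d(x,y):v\in V_k\text{ active},\ x\in E_v\},\qquad\rho_{k+1}:=\min\{\rho_k,\kappa h\}.$$
Since $\rho_k\geq\rho_v/2\geq t_v$ on $E_v$, we have
\begin{equation}\label{e:drop}
\rho_{k+1}(x)=\kappa h(x)\leq\kappa Mt_v(x)\leq10^{-4}\rho_k(x)\quad\text{for all }x\in E_v.
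\end{equation}

Give each $y\in V_{k+1}$ an active \emph{parent} $v\in V_k$ with $d(y,v)\leq 2\cdot10^{-4}\rho_v$. Then $B_y\subset B(v,10^{-3}\rho_v)$ and $h_y:=h(y)=\rho_y/\kappa\leq M\rho_v/2$. Also choose an active $v_y\in V_k$ and a point $x_y\in E_{v_y}$ with
\begin{equation}\label{e:witness}
Mt_{v_y}(x_y)+d(x_y,y)\leq1.05h_y.
\end{equation}
Since $d(v,v_y)\leq M\rho_v+10^{-3}\rho_{v_y}$, we have $\frac12\leq\rho_{v_y}/\rho_v\leq2$. So at most $C$ vertices occur as $v_y$ for the children of a given parent, and each vertex occurs in this way for at most $C$ parents.

Call a child $y$ of $v$ \emph{large} if $h_y>\rho_v/400$. A vertex has at most $C_\kappa$ large children. If $y$ is not large, then $h_y\leq\rho_{v_y}/200$ and $x_y\in G_{v_y}$. With $c(\kappa)$ from Lemma \ref{l:pack}, call $y$ \emph{detached} if it is not large and
$$b(y',r)\geq c(\kappa)\quad\text{for all }y'\in B_y\text{ and }r\in[1.3h_y,1.4h_y].$$
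All other children are \emph{attached}. We estimate the two kinds separately.

\begin{lemma}\label{l:attached}
The set $\mathcal A_v$ of attached children of an active vertex $v\in V_k$ satisfies
$$\sum_{y\in\mathcal A_v}\Phi_y\leq\frac14\Phi_v+C_*I_v,\quad\text{where}\quad I_v:=\int_{E_v}J(x;\rho_{k+1}(x),\rho_k(x))\,d\mu(x).$$
\end{lemma}

\begin{proof}
First, every ball $B(z,\varrho)$ satisfies
\begin{equation}\label{e:area}
\sum\{\rho_y^m:y\in\mathcal A_v,\ \rho_y\leq\varrho,\ B_y\cap B(z,\varrho)\neq\emptyset\}\leq C_\kappa\varrho^m.
\end{equation}
This is clear for the large children. Split the others into $C$ families, in each of which $v_y$ is constant and $d(y,\tilde y)\geq3\max\{\rho_y,\rho_{\tilde y}\}$. For each $y$, pick a point $y'\in B_y$ at which the condition for being detached fails. Then apply Lemma \ref{l:pack} to the pairs $(y',h_y)$ in each family, with $\zeta=\kappa$ and the ball $B(z,\varrho/\kappa)$.

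For a Borel set $Y$, let $a(Y)=\sum\{\rho_y^m:y\in\mathcal A_v,\ B_y\cap Y\neq\emptyset\}$. Then $a(Y)\leq C_\kappa\rho_v^m$ by \eqref{e:area}. By H\"older's inequality and bounded overlap,
\begin{equation}\label{e:holder}
\sum_{y\in\mathcal A_v}\rho_y^{ms}\mu(B_y\cap Y)^{1-s}\leq C\,a(Y)^s\mu(B_v\cap Y)^{1-s}.
\end{equation}
We will cover $B(v,10^{-3}\rho_v)$ by three sets for which the right side is under control. If $x\in E_v$ and $t=t_v^*(x)>\tau_v$, then $x$ is not regular above $t/2$. There are three possible reasons.

\emph{High density.} Consider the points for which (R1) fails at some $r\in(t/2,t]$. They are covered by balls $B(x_i,5r_i)$, where the balls $B(x_i,r_i)\subset B_v$ are disjoint and violate (R1). Thus $\sum r_i^m\leq\eta\rho_v^m$. If $B_y$ meets $B(x_i,5r_i)$, then $h_y\leq2Mr_i+5r_i+\kappa h_y$, so
\begin{equation}\label{e:ry}
\rho_y\leq3M\kappa r_i\leq r_i.
\end{equation}
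By \eqref{e:area}, $a(\bigcup B(x_i,5r_i))\leq C_\kappa\eta\rho_v^m$.

\emph{Thin balls.} Consider the points for which (R2) fails at some $r\in(t/2,t]$. Repeatedly select a point that is not yet covered and whose radius $r$ is at least half the supremum among such points. This yields a finite cover by balls $B(x_i,r_i)$ with $d(x_i,x_j)\geq\frac12\max\{r_i,r_j\}$. Put $h_i=Mt_v(x_i)$. At most $C$ indices have $h_i>\rho_v/200$. To the others we apply Lemma \ref{l:pack} with $y_i=x_i$ and $\zeta=1/(4M)$; its hypothesis (2) follows from (R3). Hence $\sum r_i^m\leq C\rho_v^m$, with $C$ independent of $\kappa$ and $\eta$. There are closed sets $T_i\subset B(x_i,r_i)$, thin at scale $r_i$, such that
$$\sum_i\mu(B(x_i,r_i)\setminus T_i)\leq\eta\Theta_v\sum_ir_i^m\leq C\eta\mu(B_v).$$
Each $B_y$ that meets $T_i$ satisfies \eqref{e:ry}. For $\varrho=2^j\eta r_i\leq6M\kappa r_i$ with $j\geq 1$, at most $C(r_i/\varrho)^{m-1}$ of these balls have radius in $(\varrho/2,\varrho]$. Together they contribute at most $C\kappa r_i^m$ to $a(T_i)$. By \eqref{e:area}, those of radius at most $\eta r_i$ contribute at most $(10/\eta)^{m-1}C_\kappa(\eta r_i)^m$. Therefore $a(\bigcup T_i)\leq(C\kappa+C_\kappa\eta)\rho_v^m$.

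\emph{Accumulated error.} At the remaining points, (R1) and (R2) hold on $(t/2,\ell]$, but $\int_{t/2}^\ell b(x,r)^2\,dr/r>\eps$. When $2r\in(t/2,\ell]$, we have $\theta(x,r)\leq2^m\Theta_v/\eta$ and $\theta(x,2r)\geq\eta\Theta_v\geq\lambda$. By \eqref{e:drop},
$$J(x;\rho_{k+1}(x),\rho_k(x))\geq\eps\min\{1,(2^m\Theta_v/\eta)^{-s}\}.$$
Take $\eps_1<\eps$. By \eqref{e:E}, the minimum is then not $1$. By Chebyshev's inequality, these points lie in a Borel set $Y_3$ with $\mu(Y_3)\leq C_*\Theta_v^sI_v$.

Let $Y_1$ be the union of $B(v,10^{-3}\rho_v)\setminus E$, the set in \eqref{e:tau}, and the sets $B(x_i,r_i)\setminus T_i$. By \eqref{e:F}, $\mu(Y_1)\leq C(\gamma+\eta)\mu(B_v)$. Let $Y_2$ be the union of the sets $T_i$ and the high density balls $B(x_i,5r_i)$. The sets $Y_1,Y_2,Y_3$ cover $B(v,10^{-3}\rho_v)$, so \eqref{e:holder} gives
$$\sum_{y\in\mathcal A_v}\Phi_y\leq C_\kappa(\gamma+\eta)^{1-s}\Phi_v+C(\kappa+C_\kappa\eta)^s\Phi_v+C_*\Phi_v^sI_v^{1-s}.$$
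Choose $\kappa$ small, then $\eta$ and $\gamma$ small, and apply Young's inequality to the last term.
\end{proof}

\begin{lemma}\label{l:detached}
There are numbers $R_k\geq0$ with $\sum_kR_k\leq C_*\mu(U)$ such that
$$\sum\{\Phi_y:y\in V_{k+1}\text{ detached}\}\leq\tfrac12P_{k+1}+R_k.$$
\end{lemma}

\begin{proof}
For detached $y\in V_{k+1}$, put
$$B_y^*=B(y,\tfrac34h_y)\subset U,\qquad\Theta_y^*=\mu(B_y^*)/h_y^m,\qquad\Phi_y^*=\mu(B_y^*)\,(\Theta_y^*)^{-s}.$$
Let $y'\in E\cap B_y$ and $r\in[0.65h_y,0.7h_y]$. Then $B(y',r)\subset B_y^*$. Also $B(y',2r)\supset B(x_y,h_y/10)$ by \eqref{e:witness}, so (R2) gives $\theta(y',2r)\geq14^{-m}\eta\Theta_{v_y}\geq\lambda$. Hence
$$J(y';0.65h_y,0.7h_y)\geq c_\kappa\min\{1,(\Theta_y^*)^{-s}\}.$$
Take $\eps_1<c_\kappa$. With $y'=y$, \eqref{e:E} shows that $\Theta_y^*>1$. Let $I_y^*$ be the integral of the left side over $E\cap B_y$. By the last display and \eqref{e:F}, $\mu(B_y)/\mu(B_y^*)\leq\gamma+C_\kappa I_y^*/\Phi_y^*$. By concavity,
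\begin{equation}\label{e:pay}
\Phi_y\leq\Phi_y^*\big(\gamma+C_\kappa I_y^*/\Phi_y^*\big)^{1-s}\leq\gamma^{1-s}\Phi_y^*+C_*I_y^*.
\end{equation}

Next we bound $\Phi_y^*$. Let $W_y=\{z\in B_y^*:\dist(z,F_{k+1})\geq\rho_y/100\}$. Since $\rho_{k+1}$ is $\kappa$-Lipschitz, every point of $B_y^*\setminus W_y$ lies in a ball $B_{\tilde y}$ with $\tilde y\in V_{k+1}$, $d(y,\tilde y)\leq h_y$, and $\frac16\leq\rho_{\tilde y}/\rho_y\leq3$. Write $\tilde y\sim y$ for these conditions. Each vertex takes part in at most $C_\kappa$ such pairs. If $\mu(W_y)\geq\frac12\mu(B_y^*)$, then $\Phi_y^*\leq2\mu(W_y)$, because $\Theta_y^*>1$. Otherwise, $\mu(B_y^*)\leq2\sum_{\tilde y\sim y}\mu(B_{\tilde y})$. In both cases,
$$\Phi_y^*\leq2\mu(W_y)+C_\kappa\sum_{\tilde y\sim y}\Phi_{\tilde y}.$$
Insert this into \eqref{e:pay} and sum over $y$. If $\gamma$ is small in terms of $\kappa$, we obtain the stated inequality with $R_k=C_*\sum_y(I_y^*+\mu(W_y))$.

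It remains to sum over $k$. On $B_y^*$ we have $\frac14\rho_y\leq\rho_{k+1}\leq\frac74\rho_y$, so the balls $B_y^*$ of one generation have overlap at most $C_\kappa$. If $\tilde y$ belongs to a later generation and $B^*_{\tilde y}$ meets $B_y^*$, then by \eqref{e:drop},
$$10^4\rho_{\tilde y}\leq\rho_{k+1}(\tilde y)\leq\rho_y+\tfrac34(\rho_y+\rho_{\tilde y}),$$
so $h_{\tilde y}\leq h_y/100$. Thus, for each point $z$ and each $a>0$, at most $C_\kappa$ detached vertices of all generations satisfy $z\in B_y^*$ and $a\leq h_y\leq2a$. With \eqref{e:E}, this gives $\sum I_y^*\leq C_\kappa\mu(U)$. Finally, suppose that $z\in W_y\cap B^*_{\tilde y}$, where $\tilde y$ is of the same generation as $y$ or a later one. Then $\tilde y\in F_{k+1}$, so $\kappa h_y/100\leq h_{\tilde y}\leq7h_y$. Hence the sets $W_y$ of all generations have overlap at most $C_\kappa$, and $\sum\mu(W_y)\leq C_\kappa\mu(U)$.
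\end{proof}

\begin{proof}[Proof of Theorem \ref{t:A}]
The functions $\rho_k$ decrease and the sets $E_v\subset U$ of one generation have bounded overlap. So $\sum_vI_v\leq C\mu(U)$ by \eqref{e:E}. Each $P_k$ is finite, and Lemmas \ref{l:attached} and \ref{l:detached} give
$$\tfrac12P_{k+1}\leq\tfrac14P_k+R_k+C_*\sum_{v\in V_k\text{ active}}I_v.$$
Consequently,
\begin{equation}\label{e:sum}
\sum_{k}P_k\leq2P_0+C_*\mu(U)\leq Cr_0^{ms}\mu(U)^{1-s}+C_*\mu(U)<\infty.
\end{equation}
Let $F_\infty=\bigcap F_k$. In case (1), all vertices are active and $F_\infty=F_0$. In case (2), each inactive vertex has $\mu(B_v)=\Theta_v^s\Phi_v\leq C_*\lambda^s\Phi_v$. By \eqref{e:start} and \eqref{e:sum},
$$\mu(F_0\setminus F_\infty)\leq C_*\lambda^s(1+c_0^{-s})\mu(F_0)<\mu(F_0),$$
provided that $\lambda$ was chosen small enough. In both cases, $\mu(F_\infty)>0$.

Every infinite branch $v_0,v_1,\dots$ of the parent relation converges to a point of $F_\infty$ within $3\cdot10^{-4}\rho_{v_k}$ of each $v_k$. Conversely, let $z\in F_\infty$. The vertices with $d(z,v)\leq3\cdot10^{-4}\rho_v$ occur in every generation and are closed under taking parents, so by K\"onig's lemma some branch converges to $z$. Order each $V_k$, assign to $z$ the lexicographically first such branch, and let $Q_v$ be the set of $z$ whose branch passes through $v$. These are Borel sets, because the limits of the branches through a given vertex form a compact set. The set $Q_v\subset B(v,\rho_v/2)$ is the disjoint union of the sets $Q_y$ of the children of $v$. Discard the empty sets and give $Q_v$ the size $\rho_v$. Then $\Phi(Q_v)\leq\Phi_v$.

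We now connect $Q_v$ to the sets $Q_y$ by a finite bundled tree. Each large child forms its own bundle, at cost at most $C_\kappa\Phi_y$. Group the other children according to the vertex $v'=v_y$. Let $g$ be the map given by Lemma \ref{l:embed} on $G_{v'}$, with $\xi=1/2$. By (R1),
$$\mu(Q_y)\leq\mu(B(x_y,3h_y))\leq C_*\Theta_{v'}\rho_y^m.$$
By \eqref{e:embed} and \eqref{e:witness}, Lemma \ref{l:layers} applies to the group, with the points $g(x_y)$, $\ell=\rho_v$, $L=C_\kappa$, and $\Theta=C_*\Theta_{v'}$. It yields a tree of cost at most $C_*(\Phi_{v'}+\sum_y\Phi_y)$. We merge the roots of these trees into $Q_v$.

Doing this for all $v$, we obtain bundled trees rooted at the sets $Q_v$, $v\in V_0$, of total cost at most $C_*\sum_kP_k<\infty$. By Theorem \ref{t:tree}, $\mu\res F_\infty$ is $m$-rectifiable. This contradicts the choice of $E_0$.
\end{proof}

\section{Proofs of the corollaries}

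Corollary \ref{c:euclid} follows from \eqref{e:cheb} and Theorem \ref{t:A}(1) with $s=1/m$. The next lemma passes from uncentered to centered numbers by standard arguments. Together with \eqref{e:cheb}, it shows that Theorem \ref{t:A} contains Theorems \ref{t:BS}(1) and \ref{t:ENV}.

\begin{lemma}\label{l:center}
Let $\mu$ be a locally finite Borel measure on $\RR^n$.
\begin{enumerate}
\item Let $0<p<\infty$. If $0<\lD(\mu,x)\leq\uD(\mu,x)<\infty$ and $\int_0^1\beta_p(x,r)^2\,dr/r<\infty$ almost everywhere, then $\int_0^1\cbeta_p(x,r)^2\,dr/r<\infty$ almost everywhere.
\item If $\int_0^1\beta_2(x,r)^2\theta(x,r)\,dr/r<\infty$ almost everywhere, then for each $\lambda>0$ we have $\int_0^1\cbeta_2(x,r)^2\chi_{\{\theta(x,r)\geq\lambda\}}\,dr/r<\infty$ almost everywhere.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Almost every $x$ is a $\mu$-density point of a set on which $\theta(y,r)$ is bounded uniformly for $r\leq1$. Fix such a point, allow constants to depend on it, and let $r$ be small. For some $c>0$, the $cr$-neighborhood of any $(m-1)$-plane contains at most half of the mass of $B(x,r/2)$. Let $L_r$ be an optimal plane for $\beta_p(x,r)$. Since $\beta_p(x,r/2)\leq C\beta_p(x,r)$, three quarters of the mass of $B(x,r/2)$ lies within $C\beta_p(x,r)r$ of both $L_r$ and $L_{r/2}$. In particular, $\dist(x,L_r)\leq Cr$. We can pick $m+1$ points of this kind, each at distance at least $cr$ from the affine span of its predecessors. If $\beta_p(x,r)$ is small, the point of $L_{r/2}$ nearest to $x$ is an affine combination, with bounded coefficients, of their projections onto $L_{r/2}$. Hence
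$$\dist(x,L_r)\leq\dist(x,L_{r/2})+C\beta_p(x,r)r,$$
and this is trivial if $\beta_p(x,r)$ is not small. Iterating, and translating $L_r$ to pass through $x$, we get $\cbeta_p(x,r)\leq C\sum_{j\geq0}2^{-j}\beta_p(x,2^{-j}r)$. Now apply Minkowski's inequality.

(2) Let $E$ be a compact set on which the given integral is bounded. Let $F\subset E$ be a compact set such that $\mu(E\cap B(x,r))\geq\frac12\mu(B(x,r))$ for all $x\in F$ and $r\leq r_1$, where $r_1\leq1/3$. Countably many such sets $F$ carry $\mu$. Fix $r\leq r_1$, and let $\{z_i\}$ be a maximal $r$-separated subset of $F_r=\{x\in F:\theta(x,r)\geq\lambda\}$. Let the plane $L_i$ minimize $e_i=r^{-2}\int_{B(z_i,2r)}\dist(y,L_i)^2\,d\mu$. For $x\in B(z_i,r)\cap\spt\mu$,
$$\cbeta_2(x,r)^2\leq\frac{2\dist(x,L_i)^2}{r^2}+\frac{2e_i}{\mu(B(x,r))},\qquad e_i\leq Cr^m\beta_2(x,3r)^2\theta(x,3r).$$
Covering $B(z_i,r)$ by $C$ sets of diameter $r$ shows that $\int_{B(z_i,r)}\mu(B(x,r))^{-1}d\mu(x)\leq C$. Integrate the first inequality over $B(z_i,r)$, and average the second over $E\cap B(z_i,r)$, which has measure at least $\lambda r^m/2$. We obtain
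$$\int_{F_r}\cbeta_2(x,r)^2\,d\mu\leq C\sum_ie_i\leq\frac C\lambda\int_E\beta_2(x,3r)^2\theta(x,3r)\,d\mu.$$
The right side is integrable on $(0,r_1)$ with respect to $dr/r$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:char}]
Sufficiency follows from \eqref{e:cheb} and Theorem \ref{t:A}(1). Conversely, let $\mu\ll\Haus^m$ be $m$-rectifiable. Then its density exists and is positive and finite almost everywhere \cite[Chapter 16]{Mattila}. By Tolsa's theorem \cite{Tolsa-n}, $\int_0^1\beta_2(x,r)^2\,dr/r<\infty$ almost everywhere. Since $\beta_p\leq\beta_2$, Lemma \ref{l:center}(1) applies.
\end{proof}

\section{Proof of Theorem \ref{t:B}}

In parts (2)--(4), we use the fact that a measure on $\RR^n$ whose lower $m$-density vanishes almost everywhere is purely $m$-unrectifiable \cite[Lemma 2.7]{BS1}.

\begin{proof}[Proof of (1)]
We use a Cantor set of the kind described in \cite[\S1]{BS4}. There, the fact that such a set does not lie in a Lipschitz image of the plane is attributed to Alberti and Cs\"ornyei.

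Let $L=2^{m+1}$ and $\ell_k=L^{-k}/(k+1)$. Start with the unit cube $Q_0\subset\RR^{m+1}$. In each cube of generation $k$, place $(L/2)^{m+1}=L^m$ cubes of side $\ell_{k+1}$ at mutual distance at least $\ell_{k+1}$. Let $\mu$ give each cube of generation $k$ the mass $L^{-mk}=((k+1)\ell_k)^m$. Then $\theta(x,r)\geq c\log(1/r)^m$ on $\spt\mu$, so $J^0<\infty$ there when $s>1/m$.

Let $f:Y\to\spt\mu$ be $1$-Lipschitz, where $Y\subset\RR^m$ is compact, and put $\nu=\mu\res f(Y)$. For $Q$ of generation $k$, let $v(Q)$ be the volume of the open $\ell_k/2$-neighborhood of $f^{-1}(Q)$. These neighborhoods are disjoint within each generation. By the Brunn--Minkowski inequality,
$$v(Q)^{1/m}\geq\Big(\sum_{Q'\text{ child of }Q}v(Q')\Big)^{1/m}+c\,\frac{\nu(Q)^{1/m}}{k+1}.$$
Downward induction from generation $n$ gives $v(Q)^{1/m}\geq c\,\nu(Q)^{1/m}\sum_{i=k}^n1/(i+1)$. Take $Q=Q_0$ and let $n\to\infty$ to see that $\nu=0$.
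\end{proof}

\begin{proof}[Proof of (2)]
Work in $\RR^5$, with closed unit ball $B$. For the ten vectors $e=\pm e_i$, let $S_e(x)=(8e+x)/9$. The balls $S_e(B)\subset B\setminus\{0\}$ are at mutual distance greater than $1$. For $0<a<1$, define
$$\pi^0=\delta_0,\qquad\pi^{j+1}=(1-a)\delta_0+\frac a{10}\sum_e(S_e)_\#\pi^j.$$
A ball centered at an atom of $\pi^{j+1}$ either contains $0$ or meets only one $S_e(B)$. By induction, in every ball centered at an atom of $\pi^j$, a single atom carries at least the fraction $1-a$ of the mass. The $10^j$ atoms of the last generation, which we call \emph{terminal}, have mass $(a/10)^j$ each and are at distance at least $9^{-j}$ from all other atoms. For large $k$, let $\pi_k$ be this measure with
$$j=j_k=\lceil30\log\log k\rceil,\qquad a=a_k=k^{-1/j_k}\to0,$$
and put $\Theta_k=k\log^2k$.

We construct finitely supported measures $\mu_k$, starting at a large index with a unit point mass. Given $\mu_k$, choose $d_k>0$ less than a tenth of every distance between its atoms, and less than $2^{-k}$ times the mass of every atom. Then choose $\delta_k\leq\delta_{k-1}/2$ very small in terms of $\mu_k$ and $d_k$. Replace an atom of mass $w$ by $n^2$ copies of $\pi_k$, each of mass $w/n^2$ and dilated by $\varrho=w/(n^2\Theta_k)$, centered on a planar $n\times n$ grid of mesh $20\varrho$ through the atom. Since $n\varrho\to0$ as $n\to\infty$, we can take $n$ so large that all copies lie within $\delta_k$ of the atom. This defines $\mu_{k+1}$. In the weak limit $\mu$, each atom of $\mu_k$ becomes a cluster of radius at most $2\delta_k$.

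Let $x\in\spt\mu$, and let $w$ and $\varrho$ be the values associated with $x$ at stage $k$. For $3\varrho\leq r\leq d_k$, we have $\mu(B(x,r))\geq c\min\{w,\Theta_kr^2/\varrho\}$. These radii contribute at most $C(2^{-k}+1/\Theta_k)$ to $J^0(x)$. For $d_{k+1}\leq r\leq3\varrho$, the ball $B(x,2r)$ meets only one copy of $\pi_k$. Unless $2r$ is within $4\delta_{k+1}$ of a distance between two atoms of $\mu_{k+1}$, it contains the same clusters as the ball of radius $2r$ about the atom near $x$, and it meets no others. One cluster then carries the fraction $1-a_k$ of its mass. Projecting onto a line through $x$ and that cluster, we see that $b_\omega(x,2r)\leq C\delta_{k+1}/r$ once $a_k\leq\omega$. So these radii contribute at most $2^{-k}$ if $\delta_{k+1}$ is small. Thus $J^0(x)<\infty$.

On the other hand, $x$ lies in the cluster of a terminal atom of stage $k$ with probability $a_k^{j_k}=1/k$, independently in $k$. By the Borel--Cantelli lemma, this happens infinitely often at almost every $x$. Whenever it does,
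$$\theta(x,9^{-j_k}\varrho/2)\leq2\Theta_k(9a_k/10)^{j_k}\leq2/\log k.$$
Hence the lower density vanishes almost everywhere.
\end{proof}

\begin{proof}[Proof of (3) and (4)]
We adapt the layered examples of \cite{MO,Tolsa-p}. For $k\geq2$, the probability measure $\mu_k$ will be $\sqrt k\,\Haus^m$ on a finite union of disjoint, closed, horizontal $m$-cubes in $\RR^{m+1}$. To pass to $\mu_{k+1}$, first move the fraction $1/k$ of the mass of each cube uniformly to its vertical translate by $h_k$. Then divide all cubes into cubical cells of diameter at most $d_k$, and shrink each cell about its center, keeping its mass, until its density is $\sqrt{k+1}$. Choose $h_k\gg d_k\gg h_{k+1}$, each sufficiently small in terms of $k$ and all earlier choices. Let $\mu$ be the weak limit. Let $\xi_k(x)=1$ if $x$ was lifted at stage $k$, and $\xi_k(x)=0$ otherwise. These variables are independent and have mean $1/k$.

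Let $k$ be large and $\sqrt{h_kh_{k+1}}\leq r\leq\sqrt{h_{k-1}h_k}$. The ball $B(x,r)$ meets only mass that comes from one cube of $\mu_k$, whose side is much larger than $r$. This mass forms a lower and an upper sheet, each of thickness at most $2h_{k+1}$. The upper sheet has mass at most $Cr^m/\sqrt k$ in the ball when $r\geq h_k/2$. Put $\delta_k=k^{-1/(2m)}$.

If $\xi_k(x)=0$ or $r<(1-\delta_k)h_k$, then the sheet of $x$ carries all but the fraction $C/k$ of the mass of the ball, so $b_\omega(x,r)\leq Ch_{k+1}/r$. If $\xi_k(x)=1$ and $r>(1+\delta_k)h_k$, then the lower sheet has mass at least $c\sqrt k\,\delta_k^{m/2}r^m=ck^{1/4}r^m$ in the ball. In that case, the uncentered version of $b_\omega(x,r)$ is at most $Ch_{k+1}/r$, while $b_\omega(x,r)\leq Ch_k/r$ and $\theta(x,r)\geq ck^{1/4}$. The remaining radii have logarithmic measure at most $C\xi_k(x)\delta_k$. Up to the contribution of finitely many stages, the integrals in (3) and (4) are therefore at most
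$$C\sum_k\Big(\frac{h_{k+1}}{h_k}+\xi_k(x)\big(\delta_k+k^{-s/4}\big)\Big),$$
which has finite mean. However, $\xi_k(x)=1$ for infinitely many $k$ at almost every $x$, and for these $k$ we have $\theta(x,h_k/2)\leq C/\sqrt k$. Thus the lower density vanishes almost everywhere.
\end{proof}

\end{document}
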